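\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mainthm}{Theorem}
\numberwithin{equation}{section}
\def\PP{\mathbb P}\def\CC{\mathbb C}\def\ba{\mathbf a}\def\be{\mathbf e}
\def\cO{\mathcal O}\def\cH{\mathcal H}\def\cK{\mathcal K}\def\cT{\mathcal T}
\def\cQ{\mathcal Q}\def\cP{\mathcal P}\def\EE{\mathbb E}
\def\rk{\operatorname{rk}}\def\Cov{\operatorname{Cov}}\def\GL{\mathrm{GL}}
\title{Hilbert Functions of General Forms:\\ Fr\"oberg's Formula with Finitely Many Exceptions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
It is shown that, for each $n$ and $r$, Fr\"oberg's conjecture on $r$ general complex forms in $n$ variables fails for at most finitely many irredundant sequences of degrees. More generally, Fr\"oberg's formula holds on every $n$-dimensional standard graded Cohen--Macaulay domain once the $n$-th smallest degree is large. The smaller degrees and the ratios of the degrees are unrestricted.

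The main tools are a stability property of Koszul homology on the space of forms, and a specialization to forms through a zero-dimensional scheme.
\end{abstract}

\section{Introduction.}
We study the Artinian quotients of a standard graded $\CC$-algebra $A$ by general forms $f_1,\dots,f_r$ of degrees $d_1\le\dots\le d_r$. The expected Hilbert series is
\begin{equation}\label{fro}
\Big[\,H_A(z)\prod_i(1-z^{d_i})\Big],
\end{equation}
where the brackets truncate a series at its first nonpositive coefficient. R.~Fr\"oberg conjectured that this is correct for polynomial rings \cite{F}.

In Section \ref{boxes} we compute the Koszul homology to leading order on products of lines. In Section \ref{tiling} we carry the result to projective space. In Section \ref{stab} we show that the first homology, viewed as a sheaf on the space of forms, is stable with a definite margin. In Section \ref{points} we use this margin to determine the ideal and the syzygies of forms through many general points. In Section \ref{final} we let the forms move off the points, which gives the exact Hilbert function.

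\subsection{General forms and their inverse systems.}
\subsubsection{Earlier work.}
The conjecture is classical for $r\le n$. It was proved for $n=2$ by Fr\"oberg \cite{F} and for $n=3$ by D.~Anick \cite{An}. For $r=n+1$ it follows from work of R.~Stanley \cite{St}. For forms of one degree $d$, M.~Hochster and D.~Laksov settled degree $d+1$ \cite{HL}, and G.~Nenashev settled many large values of $r$ \cite{Ne}. M.~Boij, E.~Dannetun and S.~Lundqvist reached degree $d+2$ for $d>2$, and degree $2d-1$ for large $n$ \cite{BDL}. Q.~Wang treated six forms in four variables for $d\le30$, and in two ranges of degrees for large $d$ \cite{Wa}.

A.~Iarrobino used inverse systems to relate the problem, through powers of linear forms, to fat points \cite{Ia}. Such powers often miss the expected series \cite{BL}. Y.~H.~Cho and Iarrobino described the inverse system of a zero-dimensional scheme as a sum of local contributions, and used it to reach the maximal Hilbert function for Gorenstein quotients of large socle degree \cite{CI}. Our last step also works inside the inverse system of a finite scheme, one point at a time.

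\subsubsection{Main result and consequences.}
\begin{mainthm}{\sc Hilbert series of general forms.}
Let $A$ be a standard graded Cohen--Macaulay domain over $\CC$ of dimension $n\ge2$, and let $r>n$. There is a constant $C(A,r)$ such that, whenever $d_n\ge C(A,r)$, the quotient of $A$ by general forms of degrees $d_1\le\dots\le d_r$ has Hilbert series \eqref{fro}.
\end{mainthm}

Call a degree sequence \emph{irredundant} if general forms of these degrees generate their ideal minimally. For fixed $n$ and $r$, it follows that Fr\"oberg's conjecture has at most finitely many irredundant counterexamples (Corollary \ref{finite}). The constant is not effective, and we do not settle the conjecture in small degrees.

Several ingredients adapt known ideas. Section \ref{boxes} uses degenerations of Horace type \cite{AH}. Section \ref{points} uses the Grauert--M\"ulich argument \cite{OSS}, and differentiation in parameter directions as in \cite{EKL}. The last step uses Rado's theorem on transversals \cite{Ra}.

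\subsection{Notation and basic facts.}
We write $R$ for the coordinate ring of the projective space under discussion. For $f=(f_1,\dots,f_r)$, let $K(f)$ be the Koszul complex and $H_j(f)_t$ its homology in degree $t$. A superscript $i$ on a list means that the $i$-th entry is omitted. There is an exact sequence
\begin{equation}\label{les}
H_j(f^i)_{t-d_i}\to H_j(f^i)_t\to H_j(f)_t\to H_{j-1}(f^i)_{t-d_i}\to H_{j-1}(f^i)_t .
\end{equation}
Hence the vanishing of $H_j$ in all degrees $\le t$ passes to subsequences. A deformation $f+\lambda q$ defines
\begin{equation}\label{first}
\phi_q:H_1(f)_t\to H_0(f)_t,\qquad z\mapsto\textstyle\sum z_iq_i .
\end{equation}
For general $\lambda$ the rank of $K_1\to K_0$ rises by at least $\rk\phi_q$. In particular $\phi_q=0$ when $f$ is general. If $f$ vanishes on a finite set $Z$, we let $H_1^-\subset H_1$ consist of the classes of syzygies whose entries all vanish on $Z$.

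For a list $\ba$ of positive reals put $a_S=\sum_{i\in S}a_i$ and
\[
\chi_p(\ba;\tau)=\frac1{p!}\sum_{a_S<\tau}(-1)^{|S|}(\tau-a_S)^p,\qquad
\alpha_p(\ba)=\sup\{\tau:\chi_p>0\text{ on }(0,\tau)\}.
\]
Then $\chi_{p+1}'=\chi_p$ and $\chi_p(\ba;\tau)=\chi_p(\ba^i;\tau)-\chi_p(\ba^i;\tau-a_i)$. Thus $\chi_p(\ba^i;\tau)=\sum_{j\ge0}\chi_p(\ba;\tau-ja_i)$, and $\alpha_p(\ba)\le\alpha_p(\ba^i)$. With at most $p$ entries $\alpha_p=\infty$. With $p+1$ entries $\alpha_p$ is their sum.

\begin{lemma}\label{num}{\sc Unimodality.}
Let $0<\tau<\alpha_{p+1}(\ba)$.
\begin{enumerate}[\rm(i)]
\item For each $i$ we have $\tau-a_i<\alpha_p(\ba^i)$.
\item If $\tau>\alpha_p(\ba)$ then $\chi_p(\ba;\tau)\le0$, strictly if at least $p+2$ entries are less than $\tau$.
\end{enumerate}
\end{lemma}
\begin{proof}
We induct on the length of $\ba$. If (i) failed, $\chi_{p+1}(\ba^i;\cdot)$ would be nonincreasing on $[\tau-a_i,\tau]$, giving $\chi_{p+1}(\ba;\tau)\le0$.

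Part (ii) is immediate for $p=0$. Otherwise choose $a_i<\tau$ and put $\varphi=\chi_p(\ba^i;\cdot)$. By (i), $\varphi(\tau-a_i)>0$. If $\tau\ge\alpha_p(\ba^i)$, then $\varphi(\tau)\le0$ and we are done. If not, then on $(0,\tau]$ the function $\varphi$ is first strictly increasing and then nonincreasing. At $\tau_0=\alpha_p(\ba)$ we have $\varphi(\tau_0)=\varphi(\tau_0-a_i)$, so $\tau_0$ lies in the second part. Therefore $\varphi\ge\varphi(\tau)$ on $[\tau_0-a_i,\tau)$. Under the extra hypothesis $\varphi$ decreases strictly just before $\tau$, so this inequality is strict.
\end{proof}

We call $\ba$ \emph{essential} in dimension $m$ if it has at least $m+2$ entries, all less than $\alpha=\alpha_m(\ba)$. Then $\chi_m(\ba^i;\alpha)=\chi_m(\ba^i;\alpha-a_i)>0$, and Lemma \ref{num} gives
\begin{equation}\label{ess}
\alpha-a_i<\alpha_{m-1}(\ba^i)<\alpha<\alpha_m(\ba^i),\qquad \chi_{m-1}(\ba^i;\alpha)<0 .
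\end{equation}
Consequently $\chi_m'(\ba;\alpha)<0$, and any $m+1$ entries have sum greater than $\alpha$.

\section{Koszul homology to leading order.}
\subsection{Products of lines.}\label{boxes}
Let $\Sigma$ be a family of subsets of $\{1,\dots,r\}$ closed under taking subsets. To each factor of $(\PP^1)^p$ attach a \emph{column} $(\nu;\be)$, consisting of a twist $\nu$ and degrees $e_i\ge0$. For integral columns and general forms of these multidegrees, take the part of the Koszul complex of sheaves indexed by $\Sigma$. Twist it so that the term $S$ has degree $\nu-1-e_S$ on the factor in question. Let $h_{\mathbb Z}$ be the total dimension of its hypercohomology.

For real columns, multiply the $b$-th column by $N_b$, round down, and put
\[
h=\lim h_{\mathbb Z}/\textstyle\prod N_b ,
\]
where the $N_b$ tend to infinity independently.

\begin{lemma}\label{hlem}
The limit exists. It is locally Lipschitz in the twists, and it is subadditive and positively homogeneous in each column.
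\end{lemma}
\begin{proof}
Degenerate one factor to two lines, with degrees $\be,\be'$ for the forms and $\nu-1,\nu'$ for the twist. Restriction to the first line and semicontinuity show that $h_{\mathbb Z}$ is subadditive. Changing a twist by one, or multiplying a form by a linear factor, changes the complex by line bundles on a fibre. So the quotient at scales $N_b$ is at most the quotient at scales $N_b'$, plus $O(\sum 1/N_b'+\sum N_b'/N_b)$. The assertions follow.
\end{proof}

Now take $\Sigma=\{S:a_S<\tau\}$, take $p$ columns equal to $(\tau;\ba)$, and add a last column $(\nu;\be)$. Up to the factor $p!$, the normalized Euler characteristic is
\begin{equation}\label{euler}
\nu\chi_p(\ba;\tau)+\sum_ie_i\chi_p(\ba^i;\tau-a_i).
\end{equation}
For $\be=\ba$ this equals $(\nu-\tau)\chi_p+(p+1)\chi_{p+1}$. When $\chi_p(\ba;\tau)\ne0$, we call $\be$ \emph{balanced} if $h=0$ for some $\nu$. This $\nu$ must be the root of \eqref{euler}. By Lemma \ref{hlem} the balanced vectors form a convex cone. Let $\mathbf 1_i$ be the $i$-th unit vector.

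\begin{proposition}\label{asym}{\sc Asymptotic vanishing.}
\begin{enumerate}[\rm(i)]
\item Take general forms on $(\PP^1)^p$ of degree $\lfloor a_iN\rfloor$ in each factor. Their Koszul homology $H_j$ in degree $\lfloor\tau N\rfloor$ has dimension $o(N^p)$ in these cases: $j\ge1$ and $\tau\le\alpha_p$; $j=0$ and $\tau>\alpha_p$; $j\ge2$ and $\tau<\alpha_{p+1}$.
\item If $\tau<\alpha_{p+1}$ and $\chi_p(\ba;\tau)\ne0$, then $\ba$ is balanced. If $\tau<\alpha_p$, then each $\mathbf 1_i$ is balanced.
\end{enumerate}
\end{proposition}
\begin{proof}
We induct on $p$, and then on the length of $\ba$. The empty list is trivial.

(i) This is clear for $p=0$. For $p>0$ we may add entries larger than $\tau$, so that $\alpha_p$ is finite. Apply (ii) in dimension $p-1$ at twists $u\uparrow\alpha_p$. The root $\nu=u-p\chi_p/\chi_{p-1}$ tends to $\alpha_p$, because $\chi_p$ is piecewise polynomial. Hence all homology is negligible at $\alpha_p$.

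Now move the twist from $\alpha_pN$ to $\tau N$ by unit steps, taking the factors in rotation. Going down, the increase of $H_j$ is bounded by $H_{j+1}$ of a fibre. Going up, the increase of $H_0$ is bounded by $H_0$ of a fibre. By (i) in dimension $p-1$ and dominated convergence, the total is $o(N^p)$ in the first two cases. The third case follows from \eqref{les} and Lemma \ref{num}(i).

(ii) Fix $i$ and put $\varphi=\chi_p(\ba^i;\cdot)$. If $\tau\le a_i$, then $\mathbf 1_i$ is balanced with $\nu=0$. Otherwise $\varphi(\tau-a_i)>0$, and there are three cases.

\emph{Case $\varphi(\tau)=0$.} By (i) the homology of $f^i$ at $\tau$ is negligible. So $\mathbf 1_i$ is balanced with $\nu=1$.

\emph{Case $\varphi(\tau)<0$.} By induction $\ba^i$ is balanced at $\tau$ and at $\tau-a_i$. By \eqref{euler} the two roots satisfy $\nu'>\tau$ and $\nu''<\tau-a_i$. Put
\begin{equation}\label{lam}
\lambda_i=\nu'-\nu''>a_i .
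\end{equation}
Give $f_i$ degree $\lambda_i$ in the last factor, and specialize it to zero. The complex with twist $\nu'$ splits into two complexes with $h=0$. So $\ba+(\lambda_i-a_i)\mathbf 1_i$ is balanced.

\emph{Case $\varphi(\tau)>0$.} Here $p\ge1$, and $\varphi$ is positive and unimodal on $[\tau-a_i,\tau]$, with different values at the ends. We show that $\mathbf 1_i$ is balanced. Put $\nu(u)=\pm1/\varphi(u)$, with the sign chosen so that $\nu(\tau)>\nu(\tau-a_i)$. By unimodality the interval is a finite union of intervals of two kinds: those at whose ends $\nu$ takes equal values, and those on which $\nu$ increases strictly. Cut the latter into steps of length at most $\delta$.

Specialize $f_i$ to a product with one factor for each resulting interval $[u,u']$. This factor has degree $u'-u$ in the first $p$ directions and $\nu(u')-\nu(u)$ in the last. Then $h$ is at most the sum of the values of $h$ for the cones of the factors acting on $K(f^i)$.

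For an interval of the first kind, the cone is pulled back from $(\PP^1)^p$, up to a twist. Its list $(\ba^i,u'-u)$ has $\chi_p=0$ at $u'$, and has $\chi_{p+1}>0$ on $(0,u']$. By (i) it contributes zero.

Consider a step $[u,u+\delta]$ that stays away from the subset sums of $\ba^i$ and the zeros of $\varphi'$. Put $e=(\nu(u+\delta)-\nu(u))/p$. Factor further into $p$ forms, the $b$-th having bidegree $(\delta,e)$ in the $b$-th and last directions. For this form use the scale $N\delta/e$ in the last direction, and take a power of the equation of the diagonal. Its cone is filtered by restrictions of $K(f^i)$ to the diagonal. These are complexes of general forms on $(\PP^1)^p$, with twists within $O(\delta)$ of
\[
\big(u,\dots,u,\ u+\delta\nu(u)/e\big)=\big(u,\dots,u,\ u-p\varphi(u)/\varphi'(u)\big)+O(\delta).
\]
At the point on the right $h=0$, by (ii) in dimension $p-1$. So the step contributes $O(\delta^2)$. The remaining steps lie near finitely many points, and each contributes at most a constant times its length. Letting $\delta\to0$ gives $h=0$.

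Finally, $\ba$ is a positive combination of the $r$ balanced vectors found. If $\tau<\alpha_p(\ba)$, then $\varphi(\tau)>0$ for every $i$.
\end{proof}

\subsection{Passing to projective space.}\label{tiling}
Let $Y$ be $(\PP^1)^p$ or $\PP^{p-1}\times\PP^1$, with fixed large scales $N_b$ for its factors. A \emph{model} is a list $f^0$ of forms on $Y$ of multidegrees $\lfloor a_iN_b\rfloor$, together with its Koszul complex in multidegree $\lfloor\tau N_b\rfloor$. A \emph{relative} dimension or cardinality is one divided by $\dim K_0$.

\begin{lemma}\label{tile}{\sc Tiling.}
Let $d_i=a_iN+o(N)$ and $t=\tau N+o(N)$. For general forms on $\PP^p$, the relative dimension of $H_j(f)_t$ is at most that for the model, plus $O(1/\min N_b)+o(1)$. The same holds for hypercohomology when the forms have coefficients in fixed spaces $H^0(\PP^1,\cO(e_i))$.

Suppose that $f^0$ vanishes on a set $Z_0$ in the torus, of small relative cardinality, which imposes independent conditions in each of the $r$ multidegrees. Then the bound holds, also for $H_1^-$, for general forms through $k$ general points. The additional error is at most a constant times the difference of the two relative cardinalities.
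\end{lemma}
\begin{proof}
Tile $\mathbb R^p$ by boxes, or by products of alcoves of type $A$ with intervals. Give the tiles sides $(N_b+C)/N$, for a suitable constant $C$. They are the domains of linearity of a convex function $\psi$. Dehomogenize, and use the basis $\lambda^{u\psi(\gamma/u)}x^\gamma$ of $R_u$.

For each tile $Q$ inside the standard simplex, place a copy of $f_i^0$ on the exponents interior to $d_iQ$, by a unimodular change of variables and a translation. Let $f_i$ be the sum of these copies, written in the above basis. As $\lambda\to0^+$, a product of two basis elements survives exactly when $\psi$ is linear between the corresponding points. So the limit complex contains the direct sum of one copy of the model for each tile. (Terms with $a_S=\tau$ are negligible and may be dropped.) The quotient has relative dimension $O(1/\min N_b)+o(1)$. Semicontinuity gives the first two assertions.

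For the last, move the copy of $Z_0$ belonging to $Q$ by $\lambda^{-\nabla\psi|_Q}$. After rescaling, evaluation at these points converges to evaluation on the tile $Q$. By independence, a correction tending to zero makes $f$ vanish at all of them. Semicontinuity applies also to $K_1\to K_0\oplus(\CC^Z)^r$, whose kernel modulo boundaries is $H_1^-$. To adjust the number of points, use zero forms and a different number of general points on some tiles.
\end{proof}

On $\cP=\prod\PP(R_{d_i})$ the universal Koszul complex in degree $t$ has homology sheaves $\cH_j$. Let $\deg_i$ be the degree of a sheaf in the $i$-th factor, and put $\deg_\be=\sum e_i\deg_i$. \emph{For the rest of Section 2 we divide ranks and degrees by $N^p$ and omit terms $o(1)$.} These terms are uniform in the subsheaves considered.

\begin{corollary}\label{semi}{\sc Semistability.}
Let $\be$ be one of the balanced vectors in Proposition \ref{asym}(ii), with root $\nu$. Put $\cH=\cH_0$ if $\chi_p>0$, and $\cH=\cH_1$ if $\chi_p<0$. Then $\rk\cH=|\chi_p|$, and every subsheaf $\cT\subset\cH$ satisfies $\deg_\be\cT\le-\nu\rk\cT$, with equality for $\cT=\cH$. The other $\cH_j$ have rank and $\be$-degree zero.
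\end{corollary}
\begin{proof}
The ranks come from Proposition \ref{asym}(i) and Lemma \ref{tile}. Restrict to a general rational curve of multidegree $\lfloor M\be\rfloor$ and twist by $\lfloor M\nu\rfloor$. On $\PP^1$ the hypercohomology of a complex is the sum of the cohomologies of its homology sheaves. By Lemma \ref{tile} it is negligible compared with $M$ as $N$, and then $M$, tend to infinity. Apply Riemann--Roch to the $\cH_j$ and to $\cT$.
\end{proof}

\subsection{Stability with a margin.}\label{stab}
Let $p\ge1$ and $\tau<\alpha_p(\ba)$, and write $B=\cH_0$. Then $\deg_iB=\chi_p(\ba^i;\tau-a_i)$. We allow $\cP$ to have auxiliary factors, which are projective spaces of forms on which $B$ does not depend. A \emph{family} is a rationally varying subspace $\cQ$ of the inverse system $B^*\subset R_t^*$. Let $\theta=\rk\cQ/\rk B$. Let $\delta_i(\cQ)$ be the degree of its primitive Pl\"ucker vector in the $i$-th factor. Put
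\[
\Delta_i(\cQ)=\delta_i(\cQ)-\theta\deg_iB,\qquad\Delta(\cQ)=\textstyle\sum_i\Delta_i(\cQ).
\]
Each $\Delta_i$ is nonnegative, by Corollary \ref{semi}.

\begin{lemma}\label{ci}{\sc Complete intersections.}
Fix $u_0>0$ and $1\le q\le p$. There are arbitrarily small $a>0$ with the following property. For the list consisting of $q$ entries $a$, and all twists $u$ near $u_0+qa$, every family satisfies $\Delta_1\ge c\,\theta(1-\theta)$ with a fixed $c>0$.
\end{lemma}
\begin{proof}
Take $a$ small with $u_0/a\in\mathbb Z+\frac12$. Let $d$ and $t$ be the degrees corresponding to $a$ and $u$. Let $Q$ be a general fibre of $\cQ$ and $\ell$ a general linear form. On the line $f_1+s\ell^d$ the family has a polynomial basis, specializing to a basis of $Q$ at $s=0$, whose degrees have sum at most $\delta_1$. If $F(s)$ has degree $e$ and is killed by $f_1+s\ell^d$, comparison of coefficients gives $\ell^{(e+1)d}\circ F(0)=0$. Therefore
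\begin{equation}\label{line}
\delta_1\ge\sum_{j\ge1}\dim\ell^{jd}\circ Q,\qquad\text{while}\qquad\deg_1B=\sum_{j\ge1}\dim B_{t-jd}.
\end{equation}

Name the variables $y_0,\dots,y_l,x_1,\dots,x_q$, where $l=p-q$. Specialize the forms to the $x_i^d$. Then specialize $Q$ so that $Q^\perp$ is monomial and stable under $x_i\partial/\partial y_j$ and $y_j\partial/\partial y_0$. This is possible by Borel's fixed point theorem, and it does not increase the first sum in \eqref{line}.

For $\gamma\in[0,d)^q$, let $\theta_\gamma$ be the proportion of monomials $x^\gamma y^\beta$ of degree $t$ that lie outside $Q^\perp$. Passing from a set of monomials in the $y_j$ to its multiples in the next degree does not lower its density. Hence $\theta_\gamma$ is nonincreasing in each $\gamma_i$.

Suppose $l\ge1$. For fixed $\gamma$, the exponents $(\beta_1,\dots,\beta_l)$ in $Q^\perp$ form an upward closed subset of a simplex, of density $x=1-\theta_\gamma$. Let $x'$ be its density in the simplex shrunk by a factor $\lambda$. If $x'>0$, the Brunn--Minkowski inequality gives $x^{1/l}\ge\lambda x'^{1/l}+1-\lambda$. So $x'\le x^{1/\lambda}$.

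Apply this with $\ell=y_0$ and $\lambda=1-jd/(t-|\gamma|)$. One of these values of $\lambda$ lies in $[\frac13,\frac12]$. We get
\begin{equation}\label{cov}
\frac{\Delta_1}{\rk B}\ge\Cov(\theta_\gamma,G_\gamma)+3^{-l}\,\EE\,\theta_\gamma(1-\theta_\gamma),\qquad
G_\gamma=\sum_{1\le j\le(t-|\gamma|)/d}\Big(1-\frac{jd}{t-|\gamma|}\Big)^l,
\end{equation}
where $\gamma$ is weighted by its number of monomials. For $l=0$ we have $\theta_\gamma\in\{0,1\}$, and \eqref{cov} holds directly.

For a nonincreasing function $\varphi$ on the cube with uniform measure,
\begin{equation}\label{poin}
\EE|\varphi-\EE\varphi|\le4\Cov(\varphi,-|\gamma|/d).
\end{equation}
To see this, resample one coordinate at a time. It remains to treat the indicator of an initial interval of mass $v$. Its mean absolute difference is $2v(1-v)$, and its covariance is $v(1-v)/2$.

If $l\ge1$, the measure has density $1+O(a)$, and the trapezoid rule gives $G_\gamma=\frac{t-|\gamma|}{(l+1)d}-\frac12+O(a)$. These errors change the covariance by $O(a)\,\EE|\theta_\gamma-\theta|$. So for small $a$ the covariance is at least $c\,\EE|\theta_\gamma-\theta|$, and \eqref{cov} gives the lemma.

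If $l=0$, the measure is uniform. As $\gamma_1$ varies, $G_\gamma$ takes two consecutive values, the larger on an initial interval of mass $v$. Its mean is linear in the other coordinates, with slopes $-1/d$. Let $\varphi$ be the mean of $\theta_\gamma$ over $\gamma_1$. Conditioning on the other coordinates and using \eqref{poin}, we find
\[
\Cov(\theta_\gamma,G_\gamma)\ge\tfrac14\EE|\varphi-\theta|+\EE\,\varphi(1-\varphi)v(1-v).
\]
The mean of $v(1-v)$ is bounded below. Indeed $v$ is equidistributed if $q>1$, and is near $\frac12$ if $q=1$. The lemma follows.
\end{proof}

Now let $\ba$ be essential in dimension $m=p+1\ge2$. Let $\tau$ be near $\alpha=\alpha_m(\ba)$, and let $\cK=\cH_1$ for forms on $\PP^p$. For a subsheaf $\cT\subset\cK$ of relative rank $\theta$, put
\[
D_i=\theta\deg_i\cK-\deg_i\cT,\qquad D=\textstyle\sum a_iD_i .
\]

\begin{proposition}\label{margin}{\sc The margin.}
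There are $c,C>0$ and a function $\kappa(\tau)\ge0$, which is zero for $\tau\le\alpha$ and is $o((\tau-\alpha)^m)$, with the following property. For $\tau$ near $\alpha$, every $\GL_m$-invariant $\cT$ satisfies
\[
|D_i|\le CD,\qquad D\ge c\,\theta(1-\theta)-\kappa(\tau).
\]
\end{proposition}
\begin{proof}
\emph{Reduction to $H_0$.} Let $\cK'$ be the sheaf $\cH_1$ for $f^i$ at $\tau$, and let $B$ be the sheaf $\cH_0$ for $f^i$ at $\tau-a_i$. By \eqref{les}, \eqref{ess} and Corollary \ref{semi}, the sequence
\[
0\to\cK'\to\cK\to B\otimes\cO(-\mathbf 1_i)\to0
\]
is exact up to negligible sheaves. Let $\cT'\subset\cK'$ and $\cT''\subset B$ be induced by $\cT$, and put $x=\rk\cT''-\theta\rk B$.

The sheaves $\cK'$ and $B$ are constant in the $i$-th factor. Their $\ba^i$-slopes differ by the number $\lambda_i$ of \eqref{lam}. Let $D''\ge0$ be the defect of $\cT''$ in the inequality of Corollary \ref{semi} for $\ba^i$. Then
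\[
D_i\ge x+|\deg_i\cT''|,\qquad D-a_iD_i\ge-\lambda_ix+D''.
\]
Hence $D+(\lambda_i-a_i)D_i\ge0$ for all $i$. Since $\sum a_iD_i=D$, we get $D\ge0$ and $|D_i|\le CD$. So $|x|$, $|\deg_i\cT''|$ and $D''$ are $O(D)$, and the annihilator $\cQ$ of $\cT''$ has $\Delta(\cQ)\le CD$.

Order the entries increasingly and take $i=1$. It suffices to prove $\Delta(\cQ)\ge c\theta(1-\theta)-\kappa$ for invariant families $\cQ\subset B^*$, where $\theta$ now refers to $\cQ$.

\emph{The case $a_1+a_2\ge\alpha$.} The ideal of $f^1$ has density $x_0=O((\tau-\alpha)_+^p)$ in the degree of $B$. Measure everything relative to the space of all forms of this degree. Then $\sum\deg_jB=x_0$, and $\cQ^\perp$ has density $x=1-\theta(1-x_0)$.

Two general fibres of $\cQ$ lie on a curve of multidegree $(1,\dots,1)$. So they span a space of dimension at most $\rk\cQ+\sum\delta_j$. By invariance the second fibre may be replaced by a general translate. Average its orthogonal projector over the unitary group and use Schur's lemma: the two annihilators meet in density at most $x^2$. Thus
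\[
\Delta\ge x-x^2-\theta x_0\ge(1-x_0)^2\theta(1-\theta)-x_0^2 .
\]
This suffices when $p\ge2$, since $2p>m$. When $p=1$, general translates of spaces of binary forms meet properly, because the Borel-fixed subspaces form a single flag. Then $\Delta\ge\min(x,1-x)-\theta x_0\ge c\theta(1-\theta)$.

\emph{Factoring a form.} Suppose that $B$ belongs to a list $\mathbf b$ at a twist $\sigma$, where $b_1<\sigma<\alpha_p(\mathbf b)$. Write $f_1=gh$, with degrees $b_1-a$ and $a$. Let $B_g$ be defined by $g$ and the other forms at $\sigma$. Let $B_h$ be defined by $h$ and the other forms at $\sigma-b_1+a$. Assume that both twists are below the respective $\alpha_p$.

Substitute $gh+\lambda w$ for $f_1$ in the Pl\"ucker vector of $\cQ$, and take the lowest term in $\lambda$. This is an invariant family with $w$ as a new auxiliary factor. It has some degree $v$ in $w$, and degree $\delta_1-v$ in $g$ and in $h$. The kernel and image of contraction by $g$ are families $\cQ_g\subset B_g^*$ and $\cQ_h\subset B_h^*$. Put $x=\rk\cQ_h-\theta\rk B_h$.

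We have $\deg_hB_h=\deg_1B>0$ and $\deg_gB_g=\deg_1B+\rk B_h$. Let $\mu_h$ and $\mu_g$ be the corresponding slopes. Contraction has degree one in $g$, so comparison of degrees gives
\begin{align*}
\Delta_1(\cQ)-v&\ge\Delta_g(\cQ_g)+\Delta_g(\cQ_h)-(1+\mu_g)x,\\
\Delta_1(\cQ)-v&\ge\Delta_h(\cQ_g)+\Delta_h(\cQ_h)+\mu_hx.
\end{align*}
So $|x|$ and $v$ are $O(\Delta(\cQ))$. In every other factor $\delta_j(\cQ_g)+\delta_j(\cQ_h)\le\delta_j(\cQ)$, with the bound $v$ for $w$. Ranks and degrees of $B_g$ and $B_h$ in these factors add up to those of $B$. Hence $\Delta(\cQ_g)+\Delta(\cQ_h)\le C\Delta(\cQ)$. A margin for either $B_g$ or $B_h$ therefore gives one for $B$.

\emph{The case $a_1+a_2<\alpha$.} Start from $\mathbf b=\ba^1$ and $\sigma=\alpha-a_1$. Pass to $B_g$ with a very small $a$, so that $\sigma-b_1$ is no longer a subset sum of $\mathbf b^1$. Choose a maximal set of indices containing $1$ whose entries have sum less than $\sigma$. Call it $\{1,\dots,q\}$. Then $q\le p$, and $u_0=\sigma-b_1-\dots-b_q$ is positive and smaller than every other entry.

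Now pass to $B_h$ for these $q$ forms in turn, with a common small $a$. The twists stay below the respective $\alpha_p$. Indeed, after $j$ steps $\chi_p$ is the integral over $[0,a]^j$ of translates of $\chi_{p-j}(b_{j+1},\dots;\cdot)$, and Lemma \ref{num}(i) gives $\sigma-b_1-\dots-b_j<\alpha_{p-j}(b_{j+1},\dots)$. The condition for each $B_g$ follows by continuity.

We arrive at twist $u_0+qa$, where all other forms are auxiliary, and Lemma \ref{ci} applies. All conditions used are open, so the constants serve for every $\tau$ near $\alpha$.
\end{proof}

\section{When is the expected Hilbert function attained?}
\subsection{Forms through general points.}\label{points}
Let $\ba$ be essential in dimension $m\ge1$, with $\alpha=\alpha_m(\ba)$. Let $d_i=a_iN+o(N)$. Let $Z\subset\PP^m$ consist of $k=\varepsilon N^m+o(N^m)$ general points. Then $I_Z$ has regularity $\rho=O(\varepsilon^{1/m}N)$. Let $f_i\in(I_Z)_{d_i}$ be general, and put $I=(f)$. For small $\varepsilon$ the base scheme of $f$ is $Z$.

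\begin{proposition}\label{pointed}{\sc Saturation and syzygies.}
Let $\tau_1<\alpha$. For every sufficiently small $\varepsilon>0$ there is $\eta>0$ such that, for large $N$:
\begin{enumerate}[\rm(i)]
\item $H_j(f)_t=0$ for $j\ge1$ and $t\le\tau_1N$;
\item $I_t=(I_Z)_t$ for $t\ge(\alpha-\eta)N$;
\item $H_1^-(f)_t=0$ and $H_j(f)_t=0$ for $j\ge2$, when $t\le(\alpha+\eta)N$.
\end{enumerate}
\end{proposition}

The ranges in (ii) and (iii) overlap, and this is what the main theorem needs. We first show how to turn small homology into zero homology.

\begin{lemma}\label{clean}{\sc Small homology vanishes.}
Let $\varepsilon$ be small, and suppose that $H_j(f)=0$ for $j\ge2$ in degrees up to $\tau_2N$, for some $\tau_2>\alpha$. There is a constant $C$ with the following property. Let $H$ be $I_Z/I$, $H_1$ or $H_1^-$. Let $T/N$ be near $\alpha$, let $1\le b\le N/C$, and suppose $\dim H_{T+b}<\dim R_b$. Then $H_t=0$ for $t\ge T+Cb$ in the first case, and for $t\le T-Cb$ in the other two.
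\end{lemma}
\begin{proof}
We work over the function field of the family of pairs $(Z,f)$. In the degrees concerned $K_{m+1}=0$. So in these degrees the module $L=K_1/\operatorname{im}K_2$, which contains $H_1$, has a free resolution of length at most $m-1$. In particular it has no socle there.

Write a generic element of $H_T$ as $z=\sum c_jz_j$. It is killed by some nonzero $u_0(c)\in R_b$. Differentiating in $c_j$ gives $u_0^2z_j=0$. So a nonzero form $u$ of degree $2b$ kills $H_T$. It then kills $H_{\ge T}$ in the first case, and $H_{\le T}$ in the others.

Consider the following derivations in the parameters and the variables.
\begin{itemize}
\item The diagonal action of $\mathfrak{gl}_{m+1}$, and the scalings of the $f_i$.
\item The operators $x\,\partial_{yw}-y\,\partial_{xw}$. Here $x,y\in R_1$ and $w\in(I_Z)_{d_i-1}$, and $\partial_v$ differentiates $f_i$ in the direction $v$.
\item The operators $\ell\partial-\sum x_j\partial_{v_j}$. Here $\partial$ is a tangent vector moving one point of $Z$, the linear form $\ell$ vanishes at that point, and $\ell\,\partial f=\sum x_jv_j$ with tuples $v_j$ in $I_Z$.
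\end{itemize}
They have degree at most one, preserve $I_Z$, and kill or rescale each $f_i$. So they act on $H$, with the Leibniz rule. The derivatives of $u$ of order at most $2b$ have degree at most $4b$. They kill $H_{\ge T}$, respectively $H_{\le T-2b}$. We claim that their common zero set is finite.

Let $x$ be a point at which no $f_i$ vanishes. Since $d_i\ge2\rho$, the ideals $I_xI_Z$ and $I_x\cap I_Z$ agree in degree $d_i$. Hence the derivations span the whole tangent space at $(Z,f,x)$. At a common zero of this kind $u$ would vanish to order greater than its degree. So every component $W$ of the zero set lies in some $V(f_i)$.

Suppose $\dim W>0$, and let $H_W$ be its Hilbert function. Put $V_0=\PP^m$. Given $V_{j-1}\ne W$, choose a form of least degree $e_j\le4b$ vanishing on $W$ but not on $V_{j-1}$. Let $V_j\supset W$ be a component of the section. By minimality,
\[
H_{V_{j-1}}(e_j)\le(m+1)H_W(e_j-1).
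\]
So such $W$ depend on at most $m(m+1)H_W(4b)$ parameters. Containing $W$ imposes at least $H_W(d_i-\rho)$ conditions on $f_i$. Since $W$ is integral, this number is at least $\lfloor(d_i-\rho)/4b\rfloor(H_W(4b)-1)$. For large $C$ a general $f_i$ contains no such $W$. This proves the claim.

Let $J$ be generated by $m$ general forms of degree $4b$ in the ideal of the derivatives. They form a regular sequence. An element of $L_t$ killed by $J$ is an element of $\operatorname{Tor}_m(R/J,L)_{t+4mb}$, which is zero if $t+4mb\le T$. This settles $H_1$ and $H_1^-$.

In the first case, $H$ is a quotient of $I_Z/JI_Z$ in degrees $\ge T+4b$. That module has dimension at most one, so its regularity is at most $\rho+4mb$ \cite{Ca}. The $f_i$ generate its sheaf, and $R_e$ surjects onto the functions on $V(J)$ for $e\ge4mb$. Hence $H_t=0$ for $t\ge T+Cb$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pointed}]
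If $m=1$, then $f=gf'$ with $\deg g=k$ and $f'$ general, and $\alpha=\sum a_i/(r-1)$. Apply the case of two variables \cite{F} to $f'$ in degrees $t-k$ and $t-2k$. Up to $o(N)$, part (i) holds below $\alpha N-k/(r-1)$, and (ii) holds above it. Part (iii) holds below $\alpha N+k(r-2)/(r-1)$.

Now let $m=p+1\ge2$, and let $\tau$ be near $\alpha$. In Steps 1--3 we construct a model on $\PP^p\times\PP^1$, and $N$ denotes the scale on $\PP^p$.

\emph{Step 1: the fibres.} Put $d_i=\lfloor a_iN\rfloor$ and $t=\lfloor\tau N\rfloor$. Let $y$ be a general tuple through a general set $Z_0\subset\PP^p$ of $k_0=\lfloor\varepsilon_0N^p\rfloor$ points, of regularity $\rho$. For a small fixed $\varepsilon_0$ and every $i$,
\begin{equation}\label{ind}
H_{\ge1}(y^i)_{\le t-d_i}=0,\qquad (y^i)=I_{Z_0}\ \text{ in degrees }\ge t-\rho-1 .
\end{equation}
This follows from \eqref{ess} and induction on $m$, applied to the entries of $\ba^i$ below $\alpha_p(\ba^i)$. These entries form an essential list unless there are only $p+1$ of them. In that case, adjoin an entry just below their sum to get the first assertion. The second then follows from the Koszul complex of sheaves, whose terms have no higher cohomology.

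The syzygies of $y$ in degree $t$ take at the points $x\in Z_0$, independently, all values $v$ with $\sum v_j\,dy_j(x)=0$. To see this, take $u\in R_\rho$ vanishing on $Z_0\setminus x$ but not at $x$. Take multiples $w_j$ of $u^2$ with values $v_j$ at $x$. Then $\sum w_jy_j\in(uI_x)^2$, which lies in $(y)I_{Z_0}$ in degree $t$ by \eqref{ind}. So $w$ can be corrected to a syzygy without changing its values.

The same holds for each $y^i$, which has at least $p+2$ members. By \eqref{first}, replacing any one member of $y^i$ by a general form makes $H_0$ vanish in degree $t$.

Let $q_i$ be general forms. Let $L_i\subset\cP$ be the line on which $f_j=y_j$ for $j<i$, $f_i=y_i+s_iq_i$, and the later $f_j$ are general. By \eqref{les} and \eqref{ind}, $H_{\ge2}$ vanishes at every point of $L_i$. For $i<r$ so does $H_0$. Both vanish along a general line in any one factor of $\cP$. Hence they vanish outside codimension two, and there $\cK$ is a bundle.

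By \eqref{les}, the first homology of the complex on $L_i$ is a sum of copies of $\cO$ and $\cO(-1)$, of rank $\rk\cK$. Its degree is $\deg_i\cK$ for $i<r$. For $i=r$ it is $\deg_r\cK+k_0$, since the map to $H_0(y^r)_t=\CC^{Z_0}$ is $s_r$ times a constant surjection.

Let $\cT\subset\cK$ be saturated. Let $v$ be the multiplicity at $y$ of the primitive Pl\"ucker vector of its preimage in $K_1$. Substitute $f_i=y_i+s_iq_i$, and take lowest terms in $s_1,\dots,s_r$ successively, of orders $v_1,\dots,v_r$. Then $v\le\sum v_i$. The $i$-th stage defines a subbundle of the homology on $L_i$, of degree at least $\deg_i\cT+v_i$. A subbundle of a sum of copies of $\cO$ and $\cO(-1)$ has degree at most zero. Its degree is also at most the total degree plus its corank.

Suppose that $\cT$ is invariant. Use the first bound when $\theta\le\frac12$ and the second otherwise. Since $|D_i|\le CD$, we obtain
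\begin{equation}\label{mult}
v\le\theta k_0+CN^p\big(\theta(1-\theta)+D+o(1)\big).
\end{equation}

\emph{Step 2: a curve through such fibres.} Let $\beta>0$ be small and $M\gg N$. Put $e_i=\lfloor a_iM\rfloor$, $\nu=\lfloor\tau M\rfloor$ and $n_0=\lfloor\beta M\rfloor$. Let $\mathcal F$ be the irreducible family of the following data: points $s_1,\dots,s_{n_0}\in\PP^1$, sets $Z_j\subset\PP^p$ of $k_0$ general points, and forms of bidegrees $(d_i,e_i)$ vanishing on every $Z_j\times\{s_j\}$.

A general member is a curve in $\cP$. It passes through $n_0$ tuples like $y$, in general directions, and otherwise avoids any given locus of codimension two. By Step 1, its sheaf $\cH_0$ has length $n_0k_0$, its sheaves $\cH_{\ge2}$ vanish, and $E^+=\cH_1$ is a bundle of degree $\deg_\be\cK+n_0k_0$.

Let $E^-\subset E^+$ be the kernel of evaluation at all the base points. At $s_j$ the syzygies take $(r-p)k_0$ independent values, and the fibre of $E^+$ has codimension $k_0$ in $H_1$. So evaluation on this fibre has rank between $2k_0$ and $rk_0$. Therefore $\deg E^-\le\deg_\be\cK-n_0k_0$. In bidegree $(t,\nu)$ we have
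\begin{equation}\label{model}
\dim H_0=n_0k_0+h^1(E^+(\nu)),\qquad H_1=H^0(E^+(\nu)),\qquad H_1^-=H^0(E^-(\nu)).
\end{equation}

\emph{Step 3: splitting types.} Let $E$ be $E^+$ or $E^-$. Let $T\subset E$ be the sum of the summands above a gap of at least two in its splitting type. We claim that $T$ is induced by an invariant subsheaf $\cT\subset\cK$.

Take a tangent vector to $\mathcal F$ that fixes the value $f(s_0)$, where $s_0$ is general. Write it as $\dot f=(s-s_0)w$. For each $s'$ there is a tangent vector with $\dot f=(s-s')w$: multiply the velocity of $(s_j,Z_j)$ by $(s_j-s')/(s_j-s_0)$.

Differentiate a local family of cycles at the point $s'$ along this vector. The vector fixes $f(s')$, so this operation preserves cycles and boundaries. When $s'=s_j$ it also fixes $(s_j,Z_j)$, so vanishing at the base points is preserved. We obtain an $\cO$-linear map $T\to(E/T)(1)$, which is zero because of the gap.

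The fibres of $f\mapsto f(s_0)$ on $\mathcal F$ are irreducible. So the fibre of $T$ at $s_0$ depends only on $f(s_0)$ and $s_0$. By $\mathrm{PGL}_2$-invariance it depends only on $f(s_0)$. This defines $\cT$, which is invariant because $\mathcal F$ is.

The saturation of $T$ in $E^+$ has degree $\deg_\be\cT+n_0v$. At each $s_j$, the rank of evaluation on it is at least $\theta$ times the rank on $E^+$, less $CN^p\theta(1-\theta)$. By \eqref{mult} and Proposition \ref{margin},
\[
\frac{\deg T-\theta\deg E}{MN^p}\le-D+C\beta\big(\theta(1-\theta)+D\big)+o(1)\le\kappa(\tau)+o(1),
\]
provided $\beta$ is below a bound independent of $\tau$. Here $M\to\infty$ first, and then $N\to\infty$.

Between consecutive gaps the degrees of the summands vary by at most $\rk\cK$. Choose the smallest $T$, allowing $0$ and $E$, that contains all summands of degree $\ge-\nu$. We get
\[
h^0(E(\nu))\le\max\{0,\chi(E(\nu))\}+(\kappa(\tau)+o(1))MN^p .
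\]

\emph{Step 4: conclusion.} Given a small $\varepsilon$, choose $\beta=m\varepsilon/\varepsilon_0$. By \eqref{euler},
\[
\nu\rk\cK+\deg_\be\cK=(-m\chi_m(\ba;\tau)+o(1))MN^p .
\]
Apply Lemma \ref{tile} to the models \eqref{model}, and let $N$ again be the scale on $\PP^m$. In degree $\tau N+o(N)$, up to $(C\kappa(\tau)+o(1))N^m$, we have
\begin{gather*}
\dim I_Z/I\le(\chi_m(\tau)-\varepsilon)_+N^m,\qquad\dim H_1\le(\varepsilon-\chi_m(\tau))_+N^m,\\
\dim H_1^-\le(-\varepsilon-\chi_m(\tau))_+N^m .
\end{gather*}

The restrictions of the $f_i$ to a general hyperplane are general forms. As in Step 1, their $H_{\ge2}$ vanishes in degrees up to $\tau_2N$, for some $\tau_2>\alpha$. By Nakayama's lemma so does $H_{\ge2}(f)$. Thus Lemma \ref{clean} applies.

For (i), choose $\tau\in(\tau_1,\alpha)$ near $\alpha$, and require $\varepsilon<\chi_m(\tau)$. For (ii), take $\tau=\alpha-2\eta$ with $\eta$ small. In both cases we may take $b=o(N)$. For (iii), take $\tau=\alpha+2\eta$. Since $\kappa(\tau)=o(\eta^m)$, for small $\eta$ we can choose $b$ with $Cb<\eta N$.
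\end{proof}

\subsection{Releasing the points: main result.}\label{final}
\begin{theorem}\label{main}{\sc Hilbert series of general forms.}
Let $A$ be a standard graded Cohen--Macaulay domain over $\CC$ of dimension $n\ge2$, and let $r>n$. If $d_1\le\dots\le d_r$ and $d_n\ge C(A,r)$, then general forms of these degrees give the Hilbert series \eqref{fro}.
\end{theorem}
\begin{proof}
Suppose there are counterexamples with $N=d_n\to\infty$. Pass to a subsequence on which $d_i/N\to a_i\in[0,\infty]$. Let $A'$ be the quotient of $A$ by the general forms with $a_i=0$, and let $m+1\ge1$ be its dimension. It is Cohen--Macaulay. By Bertini's theorem it is reduced, and it is a domain if $m\ge1$. It is free over a linear Noether normalization $R=\CC[x_0,\dots,x_m]$, with basis in degrees $o(N)$.

Let $\alpha$ be the value of $\alpha_m$ for the finite positive $a_i$. There are at least $m+1$ of these, so $\alpha<\infty$. Call $f_i$ \emph{early} if $0<a_i<\alpha$, and \emph{late} if $a_i=\alpha$. For small $\eta$ no other forms affect the Koszul complex over $A'$ in degrees $t\le(\alpha+\eta)N$.

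We show that in each such degree $H_{\ge2}=0$ and one of $H_0$, $H_1$ vanishes, and that $H_0=0$ in the last of them. Then $\dim H_0$ is the positive part of the Euler characteristic in these degrees. Once zero it stays zero. This gives \eqref{fro}, a contradiction.

If $m\ge1$ there are at least $m+1$ early forms. Suppose first that there are exactly $m+1$. They form a regular sequence, with quotient $B$ of top degree $\alpha N+o(N)$. It remains to see that the late forms give a map $\bigoplus A'_{t-d_i}\to B_t$ of maximal rank.

In degrees $\ge(\alpha-3\eta)N$, the inverse system $B^*$ agrees with the initial part of the canonical module of $A'$. That module is torsion-free. Suppose $z$ is in the kernel, and $F\in B_t^*$ is orthogonal to the image. The vanishing of \eqref{first} gives $z_i\circ F=0$ for all $i$. Hence $z=0$ or $F=0$.

In the remaining cases, either the early list is essential, or $m=0$ and it is empty. In the first case specialize the early forms to those of Proposition \ref{pointed}, inside $R$. In the second put $Z=\PP^0$. Specialize the late forms to zero. Let $Z'\subset\operatorname{Proj}A'$ be the preimage of $Z$, which is reduced.

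The Koszul complex of the early forms over $A'$ is a sum of copies of the one over $R$, shifted by $o(N)$. Decrease $\eta$ to absorb these shifts, and so that no nonzero form of degree $\le2\eta N$ vanishes on $Z$. For $|t-\alpha N|\le\eta N$, Proposition \ref{pointed} gives
\begin{equation}\label{local}
H_0=\CC^{Z'},\qquad H_{\ge2}=0,\qquad H_1\hookrightarrow\bigoplus_{x\in Z'}\CC^{r'}\ \text{ by evaluation}.
\end{equation}
Here $r'$ is the number of early and late forms. The late forms contribute the summands $A'_{t-d_i}$ to $H_1$.

Now deform to $f+\lambda q$, with $q_i\in A'_{d_i}$. The vectors $q(x)\in\CC^{r'}$, for $x\in Z'$, can be chosen independently. The $x$-coordinate of $\phi_q(z)$ is $z(x)\cdot q(x)$. For $S\subset Z'$, let $g(S)$ be the rank of evaluation of $H_1$ on $S$. Rado's theorem \cite{Ra} says that for general $q$
\[
\rk\phi_q=\min_{S\subset Z'}\big(g(S)+|Z'\setminus S|\big).
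\]
The function being minimized is submodular, so it has a unique largest minimizer. This set is invariant under monodromy.

The monodromy is transitive on $Z'$, because the data together with a point of $Z'$ form an irreducible family. For $m\ge1$ this uses that $A'$ is a domain. For $m=0$ one varies the forms defining $A'$, and uses that $A$ is a domain. So the minimum is attained at $\emptyset$ or at $Z'$. By \eqref{local} it equals $\min\{\dim H_0,\dim H_1\}$. Thus for general forms one of $H_0$, $H_1$ vanishes in each of these degrees.

Below $(\alpha-\eta)N$ all higher homology vanishes, by Proposition \ref{pointed}(i) with a smaller $\varepsilon$, and semicontinuity. In degree $\lfloor(\alpha+\eta)N\rfloor$ the Euler characteristic is at most zero. For $m\ge1$ this holds because $\chi_m'(\alpha)<0$, and for $m=0$ because $f_n$ is late. So $H_0=0$ there.
\end{proof}

\begin{corollary}\label{finite}{\sc Finitely many exceptions.}
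For each $n$ and $r$, Fr\"oberg's conjecture over $\CC$ holds for all but finitely many irredundant sequences $(d_1,\dots,d_r)$. The same is true of \eqref{fro} on each ring $A$ as in Theorem \ref{main}.
\end{corollary}
\begin{proof}
The cases $r\le n$ and $n=1$ are classical. Otherwise a counterexample has $d_n<C(A,r)$. The quotient by the first $n$ forms then vanishes beyond a bounded degree. Irredundancy bounds the remaining $d_i$.
\end{proof}

\end{document}
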